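# The sharp rate of convergence to the infinite-message limit in interactive source coding

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two-way lossy source coding in which the smaller source alphabet has $n$ letters. We prove that $r$ messages always come within $O(n/r)$ of the sum-rate achievable with unlimited interaction. The constant is absolute: it does not depend on the source, the distortion measures or the other alphabets. We prove a matching worst-case lower bound for all $r\ge n\ge 8$. The upper bound comes from an exact simulation of arbitrary protocols. It shows that $O(\sqrt N/\varepsilon)$ rounds suffice to come within $\varepsilon$ of the information complexity of a function whose truth table has size $N$. The previous bound, due to Braverman and Schneider, was $(N/\varepsilon)^{O(N)}$, and they asked whether exponential dependence on $N$ is necessary.

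## 1. Introduction

Alice observes $X$ and Bob observes $Y$, with joint law $\mu$ on a finite set $\mathcal X\times\mathcal Y$. In an *$r$-message protocol* they alternately send $r$ messages, possibly empty. Each message is a randomized function of the sender's input and the earlier messages. Messages have finite alphabets unless stated otherwise. We identify a protocol with its transcript $\Pi$ and write

$$I_A(\Pi)=I(X;\Pi\mid Y),\qquad I_B(\Pi)=I(Y;\Pi\mid X),\qquad I_E(\Pi)=I(XY;\Pi).$$

Logarithms are natural, and $c,C$ denote positive absolute constants.

Let $d_A(x,y,z)$ and $d_B(x,y,z)$ be bounded distortion measures with finite reproduction alphabets. The $r$-message sum-rate-distortion function is

$$R_r(D_A,D_B)=\min\,\big(I_A(\Pi)+I_B(\Pi)\big).$$

The minimum is over $r$-message protocols and outputs $Z_A=g_A(X,\Pi)$, $Z_B=g_B(Y,\Pi)$ whose expected distortions are at most $D_A,D_B$. This is the operational minimum sum-rate for i.i.d. sources, by Kaspi [1] and Ma and Ishwar [2]. Put $R_\infty=\lim_r R_r$.

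### Previous results

Kaspi left open whether more messages can help. Ma and Ishwar [3] showed that two messages can beat one (see [4] for the version with bounded distortion). They then characterized $R_\infty$ and gave an iteration converging to it, while noting that no general bound on the rate of convergence was available [5].

For function computation, the corresponding quantity is the information complexity $\mathrm{IC}_\mu(f)$, the infimum of $I_A+I_B$ over protocols computing $f$ [6]. To my knowledge, the best quantitative results are these.

* Braverman, Garg, Pankratov and Weinstein [7] proved that the $r$-round gap for the two-bit AND function is $\Theta(1/r^2)$.
* Braverman and Schneider [8] proved that $(N/\varepsilon)^{O(N)}$ rounds give gap at most $\varepsilon$, where $N=|\mathcal X||\mathcal Y|$. They deduced that $\mathrm{IC}_\mu(f)$ can be computed within $\alpha$ in time $2^{\exp((N/\alpha)^{O(N)})}$.

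Braverman and Schneider posed the improvement of both of their bounds as open problems. They also noted that no interesting lower bound in terms of $N$ was known.

### New results

Let $G(n,r)$ be the supremum of $R_r-R_\infty$ over all sources with $\min(|\mathcal X|,|\mathcal Y|)\le n$, all distortion measures and all feasible distortion levels. Either party may be designated to speak first.

**Theorem 1.** *For all $r\ge n\ge 8$,*
$$c\,\frac nr\le G(n,r)\le C\,\frac nr .$$
*The upper bound holds for all $n\ge1$ and $r\ge3$.*

Say that $\Pi$ *simulates* a protocol $L$ if some function of $\Pi$ has exactly the law of $L$ on every input $(x,y)$, including inputs of probability zero.

**Theorem 2.** *For every $\mu$, every protocol $L$ and every $r\ge2$, there is an $r$-message simulation $\Pi$ of $L$, with Alice speaking first, such that*
$$I_A(\Pi)\le I_A(L)+\frac{C|\mathcal X|}{r},\qquad I_B(\Pi)=I_B(L),\qquad I_E(\Pi)\le I_E(L)+\frac{C|\mathcal X|}{r}.$$

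**Theorem 3.** *For all $n\ge8$ and $r\ge1$ there are independent $X,Y$ of full support, with $|\mathcal X|\le n$, and a protocol $L$ such that every $r$-message simulation $\Pi$ satisfies*
$$I_A(\Pi)+I_B(\Pi)\ge I_A(L)+I_B(L)+c\min(1,n/r).$$
*If $r\le n$, one can also take $|\mathcal Y|\le Cn$.*

Thus the $1/r^2$ behaviour of AND is not the worst case. Moreover, a constant accuracy can require a number of rounds exponential in the bit length of the inputs.

**Corollary 4.** *For every $f:\mathcal X\times\mathcal Y\to\{0,1\}$ and every $\mu$, the $r$-message zero-error information complexity is at most $\mathrm{IC}_\mu(f)+C\sqrt N/r$ for $r\ge3$. For $\alpha\le1/2$, one can compute $\mathrm{IC}_\mu(f)$ within $\alpha$ in time $(N/\alpha)^{O(N^2)}$.*

The running time drops from triply to singly exponential, and is polynomial in $1/\alpha$ for fixed alphabets.

**Scope.** The upper bounds cover Kaspi's source-reproduction problem and all function-computation problems. The lower-bound instances depend on $r$, and their distortion measure involves both sources. I do not claim that $n/r$ is sharp within the subclasses of source reproduction or zero-error Boolean functions.

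**Methods.** As in [8], Alice sends signals before they are needed. The new device is a single Gaussian vector, from which Bob can extract any weak signal he later needs while keeping the unused information. The lower bound uses separately convex functions of posterior martingales, a viewpoint from [5, 7, 9]. We apply it to a random walk searching for traps, and compose many searches using ideas from tree codes [10] and pointer chasing [11].

## 2. Two standard facts

**Continuity** (see [12]). Suppose $U$ takes at most $N$ values. Changing the law of $(U,V)$ by $\eta\le1/2$ in total variation changes $H(U\mid V)$ by $O(\eta\log(N/\eta))$, whatever the alphabet of $V$.

**Lemma 5 (compactness).** *Fix $r$ and finite input and output alphabets. An $r$-message protocol, even one with real messages, can be replaced by one with the same $I_A,I_B,I_E$, the same output law on every input, and message alphabets bounded in terms of the input and output alphabets alone.*

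*Proof.* Suppose Alice speaks first. Write the law of her message as $\alpha_m(x)\lambda(dm)$, where $\lambda$ is its average over $x$. Fix the continuation after each $m$. The following are then integrals of bounded functions against $\lambda$: the normalizations $\int\alpha_m(x)\,d\lambda=1$, the output probabilities, and the entropies $H(X|Y,\Pi)$, $H(Y|X,\Pi)$, $H(XY|\Pi)$. By Carathéodory's theorem, a measure with boundedly many atoms preserves all of them. Recurse on the retained continuations. ∎

Protocols with bounded alphabets form a compact set, on which costs and output laws are continuous, jointly with $\mu$. So we may pass to limits of $r$-message protocols.

## 3. Proof of Theorem 2

By Lemma 5 we may assume that $\mu$ has full support, use real messages, and allow errors that tend to zero. For Bob it suffices to prove $I_B(\Pi)\le I_B(L)$, since data processing gives the reverse inequality.

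For $\varepsilon\in\{\frac12,\frac14,\dots\}$ we construct a simulation with $O(|\mathcal X|/\varepsilon)$ messages that increases $I_A$ and $I_E$ by at most $10\varepsilon$.

### 3.1 Reduction to Gaussian steps

Write $L$ as a sequence of at most $d$ bits. Let $k\to\infty$ with everything else fixed, and put $t=k^{-1/3}$.

Whenever Alice would send a bit $S\in\{\pm1\}$, let her draw it privately and send $W_i=tS+N_i$ for $i=1,\dots,k$, where the $N_i$ are independent standard normals. Both parties continue with the bit $\operatorname{sign}\sum_iW_i$. Since $kt^2\to\infty$, all bits are decoded correctly with probability $1-o(1)$. The transcript is therefore within $o(1)$ in total variation of a noisy copy of $L$.

Given the inputs and the past, $W_i$ has the law of $v_x+U+N_i$. Here $v_x$ depends only on $x$ and the past, $|v_x|\le t$, $\mathbb EU=0$ and $|U|\le2t$. The $\chi^2$-divergence of this law from $\mathcal N(v_x,1)$ is $\mathbb Ee^{UU'}-1=O(t^4)$, where $U'$ is an independent copy of $U$.

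Replace each such message by a sample from $\mathcal N(v_x,1)$, and call this a *Gaussian step*. By the chain rule, the relative entropy between the two transcript laws is $O(dkt^4)=o(1)$ on every input.

Call the resulting protocol $\Gamma$. Its decoded output converges in law to $L$ on every input. By Pinsker's inequality and continuity, each of its three costs is at most that of $L$ plus $o(1)$. It remains to simulate $\Gamma$ for large $k$.

### 3.2 Gaussian buffers

For a positive semidefinite matrix $Q$, a *buffer of precision $Q$* is a vector $B$ with law $\mathcal N(Qe_x,Q)$ given $X=x$. Its likelihood ratio with respect to $\mathcal N(0,Q)$ is

$$\exp(B_x-Q_{xx}/2).\tag{1}$$

Hence the sum of conditionally independent buffers is a sufficient statistic for them, and is a buffer whose precision is the sum of the precisions. If $W\sim\mathcal N(v_x,1)$, then $vW$ is a buffer of precision $vv^{\mathsf T}$. This gives two operations.

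* **Refill.** Alice raises the precision from $Q$ to any $Q'\succeq Q$ by sending a fresh buffer of precision $Q'-Q$, which is added to $B$.
* **Extraction.** Suppose $Q\succeq vv^{\mathsf T}$. Consider a buffer $B'$ of precision $Q-vv^{\mathsf T}$ and a conditionally independent $W\sim\mathcal N(v_x,1)$. By sufficiency, the law of $(B',W)$ given $B'+vW$ does not depend on $x$. Bob samples from this law given $B'+vW=B$ and announces the result. He has performed Alice's Gaussian step exactly, without her help, and $B'$ is the new buffer.

### 3.3 One phase

The *visible history* consists of the messages of $\Gamma$ produced so far, together with the pruning sets and halving bits defined below. Let $p$ be the posterior of $X$ given the visible history. Buffer values are ignored in computing $p$.

A phase has parameters $(n,\varepsilon)$, where $p$ is supported on at most $n$ letters at its start. Index vectors by those letters. Put $\theta=\varepsilon^2/n$ and $l^*=\log_2(1/\varepsilon)$. Begin with an empty buffer and with *levels* $l_x=0$. Bob sends his own bits as in $\Gamma$. Each Gaussian step is handled as follows.

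1. **Prune.** Let $J=\{x:0<p_x<\theta\}$. If $J\ne\emptyset$, Alice sends a random set $S\subseteq J$. She includes each $x\in J$ independently with probability $p_x/(2\theta)$, except that she always includes $X$ if $X\in J$. Update $p$.
2. **Update levels.** Raise $l_x$ to the largest $l\le l^*$ with $p_x\le4^{-l}/n$, if there is such an $l>l_x$. Put $s_x=\varepsilon2^{l_x}$.
3. **Normalize.** Shift the step by a known constant so that $\sum_xp_xv_x=0$, and set $v_x=0$ where $p_x=0$. Now $|v_x|\le2t$. The *load* of the step is $\sum_xv_x^2/s_x$, which is at most $1/2$ for large $k$.
4. **Refill if needed.** Alice refills to precision $\operatorname{diag}(s)$ if this is the first step of the phase, if $s$ has changed, or if this step would bring the total load since the last refill above $1$.
5. **Extract.** Bob extracts the step from the buffer.

Refills are possible because $s$ never decreases. Extractions are possible because total load at most $1$ implies $\sum vv^{\mathsf T}\preceq\operatorname{diag}(s)$. All precisions and refill times are functions of the visible history.

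When the phase ends, its buffer is *retired*. We charge $Q_{XX}/2$ for a retired buffer of precision $Q$. We charge $\mathbf 1_{X\in J}\log(2\theta/p_X)$ for a pruning.

**Lemma 6.** *Condition on the visible history at the start of the phase. For large $k$, the expected number of Alice's transmissions is at most $C_0n/\varepsilon$, with $C_0$ absolute, and the expected charge is at most $3\varepsilon$. This remains true if the phase is ended at any stopping time of the visible history.*

*Proof.* **Prunings.** After a pruning, the posterior is proportional to $p_x$ outside $J$, to $2\theta$ on $S$, and to $0$ on $J\setminus S$. The normalizer is at most $1+2n\theta<2$. So after item 1, every nonzero $p_x$ is at least $\theta/2$.

Each $x\in J$ survives with probability at most $p_x+\frac12\le\frac34$, and a letter can be eliminated only once. Hence $\mathbb E\sum|J|\le4n$, where the sum is over prunings. This bounds their expected number. Since $p\log(2\theta/p)\le\theta$, their expected charge is at most $4n\theta\le2\varepsilon$.

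**The retired buffer.** When $l_x$ first becomes at least $l\ge1$, we have $p_x\le4^{-l}/n$. Thus $\mathbb P(X=x,\ l_x\text{ reaches }l)\le4^{-l}/n$. At the end of the phase,

$$\mathbb E\,Q_{XX}\le\mathbb E\,s_X\le\varepsilon+\sum_{l\ge1}\varepsilon2^l4^{-l}=2\varepsilon.$$

This proves the bound on the charge.

**Refills.** Changes of level cause at most $nl^*\le n/\varepsilon$ refills. Every refill caused by load follows an accumulated load greater than $1/2$. It therefore suffices to bound the expected total load.

Put $w_x=\min(1,\sqrt{np_x})$. If $l_x<l^*$, then $p_x>4^{-l_x-1}/n$. If $l_x=l^*$ and $p_x>0$, then $p_x\ge4^{-l_x}/(2n)$. In both cases

$$1/s_x\le2w_x/\varepsilon.\tag{2}$$

Let $\phi(u)=\log(1+\sqrt u)$ and $\Phi(p)=\sum_x\phi(np_x)$. Then $\Phi$ is concave, $0\le\Phi\le n\log2$, and

$$-u^2\phi''(u)=\frac{\sqrt u\,(1+2\sqrt u)}{4(1+\sqrt u)^2}\ge\frac18\min(1,\sqrt u).$$

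Since $p$ is a martingale, $\Phi(p)$ is a supermartingale. In a Gaussian step, the event $W\in[1,2]$ has probability at least $c$. On this event, Bayes' rule and $\sum p_xv_x=0$ give $p'_x/p_x=1+v_xW+O(t^2)$. Apply Taylor's theorem on this event and concavity off it. The linear term has mean zero, so

$$\mathbb E[\Phi(p)-\Phi(p')\mid\text{visible history}]\ge c\sum_xw_xv_x^2-O(nt^4).$$

There are at most $dk$ steps, and $dkt^4\to0$. Summing gives $\mathbb E\sum_{\rm steps}\sum_xw_xv_x^2\le Cn$. By (2), the expected total load is at most $Cn/\varepsilon$. ∎

### 3.4 A worst-case bound on the number of messages

Let $n_0$ be the least power of two with $n_0\ge|\mathcal X|$, and let $\varepsilon_0=\varepsilon$. Run phase $i$ with parameters $(n_i,\varepsilon_i)$ until $\Gamma$ ends or Alice is about to exceed $4C_0n_i/\varepsilon_i$ transmissions. In the latter case, continue $\Gamma$ in a new phase:

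* If $\varepsilon_i<1/2$, double $\varepsilon_i$ and keep $n_i$.
* Otherwise Alice sends a *halving bit*, saying which half of the support of $p$ contains $X$. Halve $n_i$, keep $\varepsilon_i$, and charge $\log2$ to the new phase.

If $n_i=1$, Bob knows $X$ and finishes alone.

The ratio $n_i/\varepsilon_i$ halves each time, so there are $O(|\mathcal X|/\varepsilon)$ messages on every execution. By Markov's inequality, phase $i$ is reached with probability at most $4^{-i}$. Its conditional expected charge is at most $5\cdot2^i\varepsilon$. The expected total charge is therefore at most $10\varepsilon$.

### 3.5 The information cost

Let $\mathcal E$ consist of all pruning sets, halving bits and retired buffers. Induction over the operations of §3.2 shows three things:

* the extracted messages have the law prescribed by $\Gamma$;
* given the inputs and the visible history, the buffers are independent and have their stated laws;
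* the visible history and the buffers are sufficient for the inputs.

So the full transcript has the same costs as $(\Gamma,\mathcal E)$.

The transition laws of $\Gamma$ do not depend on $\mathcal E$. Hence the law of $\mathcal E$ given $(X,Y,\Gamma)$ is the product of the successive laws of its components, and it does not depend on $Y$. Thus $I_B$ is unchanged.

Compare this law with the one in which pruning sets are drawn without forcing $X$ in, halving bits are fair, and retired buffers are $\mathcal N(0,Q)$. The comparison law depends only on $\Gamma$. By (1) and the definition of the charges, the expected log-likelihood ratio is the expected total charge. Therefore

$$I(X;\mathcal E\mid Y,\Gamma)\le I(XY;\mathcal E\mid\Gamma)\le10\varepsilon.$$

Let $k\to\infty$ and apply Lemma 5. Choosing $\varepsilon$ of order $|\mathcal X|/r$ proves Theorem 2 for $r\ge C_1|\mathcal X|$, with $C_1$ absolute.

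If $C_1\le r<C_1|\mathcal X|$, partition $\mathcal X$ into $O(|\mathcal X|/r)$ cells of size at most $r/C_1$. Alice names her cell in her first message, and the parties use the preceding result within that cell. Conditioning on a function of $X$ does not increase the costs of $L$, so the overhead is $O(|\mathcal X|/r)$. If $2\le r<C_1$, Alice sends $X$ and Bob samples $L$. ∎

## 4. Proof of Theorem 3

In the hard protocol, the posterior of $X$ performs a three-dimensional random walk until it meets a trap known only to Bob. We show that a simulation with small overhead must test about $K^2$ sites, one per message. We then chain $\Theta(n)$ such searches so that they cannot run in parallel. Notation in this section is independent of Section 3.

### 4.1 The instance

Fix integers $K\ge g\ge3$, and put $\rho=K^{-2}$ and $\delta=1/(20K)$. A *site* is a pair $z=(s,w)$ with $s=\pm1$, $w\in\mathbb Z^3$ and $|w|_\infty\le10K$. Its *colour* is $w\bmod g$. Associate with it the vector

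$$a_z=\big(1\pm s/2,\ 1\pm\delta w_1,\ 1\pm\delta w_2,\ 1\pm\delta w_3\big)\in[\tfrac12,\tfrac32]^8,$$

whose entries sum to $8$. Vectors of distinct sites are at Euclidean distance at least $\delta$, and at least $g\delta$ if the sites have the same colour.

A *random trap set* contains each site independently with probability $\rho$. There are $\beta$ *blocks*. Alice's input is a uniform block together with a uniform $x\in[8]$. Bob's input is independent of hers, and is a uniform block together with a random trap set.

A *search in block $\gamma$* runs as follows.

1. Alice announces a sign $s$. The current site is $(s,0)$.
2. Bob says whether the current site is a trap. If so, the search ends in a *hit*, and its outcome is the colour of the site.
3. If $K^2$ positions have been examined, or if $|w|_\infty=10K$, the search ends with outcome "miss". Otherwise Alice announces a lattice neighbour of $w$, and they return to item 2.

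If Alice's block is not $\gamma$, her choices are uniform. If it is $\gamma$, she chooses $s$ with probability $\frac12a_{(s,0)}(x)$, and moves from $z$ to $z'$ with probability $\frac16a_{z'}(x)/a_z(x)$. These probabilities sum to one because $a_z$ is affine in $z$. Bob uses his own trap set if his block is $\gamma$, and a fresh private random trap set otherwise.

Take a complete tree of depth $m$ with $q=g^3+1$ children per node, one for each outcome. Divide the blocks into $m$ equal *layers*. Each node $u$ of depth $i<m$ is labelled by a block $\gamma(u)$ in layer $i$, as specified in §4.4. The protocol $L$ starts at the root. At node $u$ it runs a search in $\gamma(u)$ and moves to the child given by the outcome.

No block is used twice. Let $P_0$ be the law of $L$ when all choices are uniform and all trap sets are fresh. Then

$$\mathbb P(L=\ell\mid X,Y)=P_0(\ell)\,a_\ell(X)\,b_\ell(Y).$$

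Both factors equal $1$ on unused blocks. On a used block, $a_\ell$ telescopes to $a_z$, where $z$ is the last site. There $b_\ell$ is the density of a random trap set conditioned on Bob's answers. Each factor averages to $1$ on every block. So $L$ has law $P_0$, and these factors are the posterior densities.

Each search hits with probability at least $1/3$. Indeed, simple random walk on $\mathbb Z^3$ has escape probability greater than $0.6$ [13]. Counting last visits, the number $R\le K^2$ of distinct points among $K^2$ positions has mean at least $0.6K^2$. Thus

$$\mathbb E[1-(1-\rho)^R]\ge(1-e^{-1})\,\mathbb ER/K^2>0.37.$$

By Doob's inequality, the walk reaches the boundary with probability at most $0.01$.

### 4.2 Posterior martingales

Let $\Pi$ be an $r$-message simulation, and identify $L$ with its output. Independent inputs remain independent given any partial transcript. So $I_A+I_B=I_E$, and the overhead is

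$$\varepsilon=I(XY;\Pi\mid L).$$

We reveal $\Pi$ one fair bit at a time. Given the past, assign to each possible message a subinterval of $[0,1]$ whose length is its conditional probability. The speaker draws a uniform point in the interval of the actual message, and reveals its binary digits until they determine the message. This ends almost surely and reveals nothing further about the inputs.

Let $(\mathcal F_t)$ be the resulting filtration, constant after the end. In one step only the speaker's posterior changes, and the conditional probability of any event at most doubles. A *checkpoint* is time $0$ or a time at which a message is completed. There are at most $r+1$ checkpoints.

Fix a block $\gamma$. For $x\in[8]$ and trap sets $\omega$, define

$$A_t(x)=8\beta\,\mathbb P(X=(\gamma,x)\mid\mathcal F_t),\qquad \nu_t(\omega)=\beta\,\mathbb P(Y=(\gamma,\omega)\mid\mathcal F_t),$$

$$U_t=\sum_xA_t(x),\qquad W_t=\sum_\omega\nu_t(\omega),\qquad B_t(z)=\sum_{\omega\ni z}\nu_t(\omega).$$

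These are bounded martingales, so optional stopping applies at all stopping times, including infinite ones.

Let $a,\nu^*$ be the versions of $A,\nu$ conditioned on $L$ alone. If the block is unused, $a$ is the all-ones vector $\mathbf 1$. Otherwise $a=a_z$ for the last site $z$. The measure $\nu^*$ is a product probability measure. Its marginal is $1$ at a hit site, and is $\rho$ or $0$ at every other site.

With $d(s,t)=s\log(s/t)-s+t$, put

$$D=D_\gamma=\frac18\sum_xd(A_\infty(x),a(x))+\sum_\omega d(\nu_\infty(\omega),\nu^*(\omega)).$$

The overhead is the expected relative entropy between the posteriors given $\Pi$ and given $L$. Hence

$$\sum_\gamma\mathbb ED_\gamma=\beta\varepsilon.\tag{3}$$

Define the *excess* $e_t(z)=(B_t(z)-2\rho W_t)_+$ and the convex, 1-Lipschitz function $f(v)=\sqrt{1+|v|^2}-1$. We have

$$f(A_\infty-a)\le CD,\quad U_\infty\le16+16D,\quad d(W_\infty,1)\le D,\quad W_\infty\le2+2D,\quad\sum_{z\text{ not hit}}e_\infty(z)\le2D.\tag{4}$$

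To check these, use $d(s,t)\ge(s-t)^2/(2\max(s,t))$ and $(s-2t)_+\le2d(s,t)$. For the last three bounds, note also that Bob's part of $D$ equals $d(W_\infty,1)+W_\infty\mathrm{KL}(\nu_\infty/W_\infty\,\|\,\nu^*)$. Relative entropy with respect to a product measure is at least the sum of the marginal relative entropies.

Finally, $\nu_\infty$ is absolutely continuous with respect to $\nu^*$, so a hit at $z$ forces $B_\infty(z)=W_\infty$. Therefore, at every stopping time $S$,

$$\mathbb P(\text{hit at }z,\ W_\infty\ge\tfrac12\mid\mathcal F_S)\le2B_S(z).\tag{5}$$

### 4.3 One search needs many messages

Let $T_z$ be the first checkpoint with $|A_t-a_z|<\delta/4$. We say that $z$ is *tested* at time $T_z$. At most one site of the block is tested at each checkpoint.

**Lemma 7.** *Hits in block $\gamma$ can be classified as blind or not blind so that*
$$\mathbb P(\text{blind hit at }z\mid\mathcal F_{T_z})\le64\rho\,\mathbf 1_{T_z<\infty},\qquad\mathbb P(\text{hit that is not blind})\le CK^2\,\mathbb ED.$$

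*Proof.* Let $M_t=W_t+\sum_ze_t(z)$, and let $\zeta$ be the first time that $U_t>32$ or $M_t>8$. Consider

$$\Psi_t=\sum_ze_t(z)\,f(A_t-a_z)\le M_t(U_t+8).$$

Each summand is a product of nonnegative convex functions, only one of whose arguments moves in a given step. So each summand is a submartingale. Also $\Psi_0=0$.

By (4), $U_t\le16+16\,\mathbb E[D|\mathcal F_t]$ and $M_t\le4+6\,\mathbb E[D|\mathcal F_t]$. On $\{\zeta<\infty\}$ we therefore have $\mathbb E[D|\mathcal F_\zeta]\ge2/3$. Only one of $U,M$ has exceeded its threshold at time $\zeta$, so $\Psi_\zeta\le C\,\mathbb E[D|\mathcal F_\zeta]$. On $\{\zeta=\infty\}$, (4) gives $\Psi_\infty\le8f(A_\infty-a)+80D\le CD$. Thus

$$\mathbb P(\zeta<\infty)+\mathbb E\Psi_\zeta\le C\,\mathbb ED.\tag{6}$$

Put $S_z=T_z\wedge\zeta$. The excess changes only in Bob's steps. During such a step, $A_t$ equals its value at the last checkpoint. If $t<T_z$, it follows that $f(A_t-a_z)\ge c/K^2$. So before $S_z$, the expected increment of the $z$-th summand of $\Psi$ is at least $c/K^2$ times that of $e(z)$. Summing over steps and sites,

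$$\sum_z\mathbb E\,e_{S_z}(z)\le CK^2\,\mathbb E\Psi_\zeta\le CK^2\,\mathbb ED.\tag{7}$$

Call a hit at $z$ *blind* if $W_\infty\ge\frac12$, $T_z<\zeta$ and $B_{T_z}(z)\le4\rho W_{T_z}$. Since $W_t\le8$ before $\zeta$, the first assertion follows from (5).

Suppose a hit at $z$ is not blind. Then $W_\infty<\frac12$, or $\zeta<\infty$, or

$$W_\infty\ge\tfrac12\quad\text{and}\quad B_{S_z}(z)>4\rho W_{S_z}.$$

The last case covers $T_z=\zeta=\infty$, because $B_\infty(z)=W_\infty$ and $4\rho<1$. The first two cases have probability at most $C\,\mathbb ED$, by (4) and (6). In the last case $B_{S_z}(z)\le2e_{S_z}(z)$, so by (5) such a hit has probability at most $4\,\mathbb Ee_{S_z}(z)$. Now apply (7). ∎

Let $\tau=\tau_\gamma=\min_zT_z$, the time at which the block is first *touched*. At a finite $\tau$ we have $|A_\tau-\mathbf 1|\ge1/2$. The submartingale $f(A_t-\mathbf 1)$ ends at a value at most $CD+2\cdot\mathbf 1_{\gamma\text{ used}}$. Hence

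$$\mathbb P(\tau<\infty)\le C\big(\mathbb P(\gamma\text{ used})+\mathbb ED\big).\tag{8}$$

We next show that the colour of a hit stays unpredictable long after the first touch. Fix $h\ge2$ and an integer $b\ge1$. Let $H_j$ be the event of a hit of colour $j$ in this block. Let $\eta_j$ be the first time that $\mathbb P(H_j|\mathcal F_t)\ge1/h$. Let $\tau^+$ be the $b$-th checkpoint after $\tau$, or $\infty$ if there is none.

**Lemma 8.** *If $g$ is large enough in terms of $h$ alone, then*
$$\sum_j\mathbb P(H_j,\ \eta_j\le\tau^+)\le CK^2\,\mathbb ED+128\rho(b+1)\,\mathbb P(\tau<\infty).$$

*Proof.* Fix $j$. Let $t_1<t_2<\cdots$ be the times after $\eta_j$ at which sites of colour $j$ are tested, with the sequence padded by $\infty$. The quantity

$$f(A_{t_{i+1}})-f(A_{t_i})-\nabla f(A_{t_i})\cdot(A_{t_{i+1}}-A_{t_i})$$

is nonnegative. If $t_{i+1}<\infty$, it is at least $c(g\delta)^2$. Indeed, the two vectors are then at least $g\delta/2$ apart and lie in $[0,2]^8$, where $f$ is strongly convex.

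On $\{t_1<\infty\}$, the sum of these quantities has conditional expectation at most $\mathbb E[f(A_\infty)|\mathcal F_{t_1}]\le U_{t_1}\le9$. So, given $\mathcal F_{\eta_j}$, the expected number of finite $t_i$ is at most $1+CK^2/g^2$. By Lemma 7, the conditional probability of a blind hit at one of these sites is at most

$$64\rho\,(1+CK^2/g^2)\le C/g^2\le\frac1{2h}.$$

Let $H_j'\subseteq H_j$ be the event that the hit is not blind, or is at a site with $T_z\le\eta_j$. On $\{\eta_j<\infty\}$ we have $\mathbb P(H_j|\mathcal F_{\eta_j})\ge1/h$, and hence

$$\mathbb P(H_j|\mathcal F_{\eta_j})\le2\,\mathbb P(H'_j|\mathcal F_{\eta_j}).$$

The time $\eta_j$ is finite on $H_j$, and $\{\eta_j\le\tau^+\}\in\mathcal F_{\eta_j}$. The sum in the lemma is therefore at most

$$2\,\mathbb P(\text{hit that is not blind})+2\sum_z\mathbb P(\text{blind hit at }z,\ T_z\le\tau^+).$$

At most $(b+1)\mathbf 1_{\tau<\infty}$ sites are tested by time $\tau^+$. Lemma 7 finishes the proof. ∎

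### 4.4 The searches cannot run in parallel

**Lemma 9.** *Let $k$ be large enough in terms of $q$ and $h$, and let each layer have $k^2$ blocks. For every $m$ there is a labelling such that*
$$|\{u\in S:\gamma(u)\in\Lambda\}|\le2|\Lambda|+|S|/h+m\tag{9}$$
*for every subtree $S$ of internal nodes containing the root, and every set $\Lambda$ with at most $k$ blocks in each layer.*

*Proof.* Choose the labels independently and uniformly. For fixed $S$ and $\Lambda$ with $|S|=s$, inequality (9) fails with probability at most $2^sk^{-2|\Lambda|-s/h-m}$. There are at most $2^{qs}$ such subtrees. Also $\sum_\Lambda k^{-2|\Lambda|}\le(1+k^{-2})^{k^2m}\le e^m$. The total failure probability is at most

$$(e/k)^m\sum_{s\ge1}\big(2^{q+1}k^{-1/h}\big)^s<1.\qquad∎$$

Use this labelling, so that $\beta=k^2m$. We will fix $h$, then $g$, then $k$ as absolute constants. We may assume $\varepsilon\le k^{-2}$, since otherwise the desired bound holds.

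Let $\Lambda$ be the set of blocks ever touched. Exactly $m$ blocks are used. By (3) and (8),

$$\mathbb E|\Lambda|\le C_2m,$$

where $C_2$ does not depend on $h,g,k$.

For each node $u$, let $\sigma_u$ be the first time at which the conditional probability that $L$ passes through $u$ is at least $1/h$. These times are finite and nondecreasing along the path of $L$. The internal nodes with $\sigma_u<\infty$ form a subtree $S$ containing the root. By Doob's maximal inequality, $\mathbb E|S|\le hm$.

Consider a node $u$ on the path of $L$ whose search hits with colour $j$. Let $u'$ be the next node, and let $\tau,\tau^+,\eta_j$ refer to the block $\gamma(u)$. At least one of the following cases holds.

**(a) $\tau<\sigma_u$.** Let $\Lambda'$ consist of the first $k$ touched blocks in each layer, with ties broken in a fixed order. At most $|\Lambda|/k$ nodes of the path have labels in $\Lambda\setminus\Lambda'$.

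For any fixed node $u$, the event $\{\tau_{\gamma(u)}<\sigma_u<\infty,\ \gamma(u)\in\Lambda'\}$ belongs to $\mathcal F_{\sigma_u}$. On this event $\sigma_u>0$. Since conditional probabilities at most double in a step, the probability at time $\sigma_u$ that $L$ passes through $u$ is at most $2/h$. By (9), the expected number of nodes in case (a) is at most

$$\frac2h\,\mathbb E|\{u\in S:\gamma(u)\in\Lambda'\}|+\frac{\mathbb E|\Lambda|}k\le\Big(\frac{4C_2+4}h+\frac{C_2}k\Big)m.$$

Choose $h$ large, then $g$ as in Lemma 8, then $k$ large enough for Lemma 9, so that this is at most $m/20$.

**(b) $\sigma_u\le\tau$ and $\eta_j>\tau^+$.** Passing through $u'$ implies $H_j$, so $\sigma_{u'}\ge\eta_j$. The interval $(\sigma_u,\sigma_{u'}]$ thus contains at least $b$ checkpoints. These intervals are disjoint along the path, so there are at most $r/b$ such nodes. Take $b=\lceil20r/m\rceil$, which makes this at most $m/20$.

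**(c) $\eta_j\le\tau^+$.** Sum Lemma 8 over all blocks and use (3). The expected number of such nodes is at most

$$CK^2\beta\varepsilon+128\,C_2m(b+1)/K^2.$$

Let $K\ge g$ be the least integer for which the second term is at most $m/20$. Then $K^2=O(1+r/m)$.

The expected number of hits is at least $m/3$. Combining the three cases,

$$\frac m3\le\frac{3m}{20}+CK^2k^2m\,\varepsilon.$$

Hence $\varepsilon\ge c/K^2\ge c\min(1,m/r)$. For $n\ge8k^2$, take $m=\lfloor n/(8k^2)\rfloor$. Then $|\mathcal X|=8\beta\le n$, and the bound follows.

For $8\le n<8k^2$, use a single search, with $m=\beta=1$. Lemma 7 gives $\frac13\le CK^2\varepsilon+64(r+1)/K^2$. Taking $K^2$ to be a large constant multiple of $r$, up to rounding, gives $\varepsilon\ge c/r$. This suffices because $n$ is bounded.

In both cases $|\mathcal Y|=\beta\,2^{O(K^3)}$, which is $O(n)$ when $r\le n$. ∎

## 5. Proof of Theorem 1

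**Upper bound.** Take any protocol meeting the distortion constraints. Apply Theorem 2 with the party holding the smaller alphabet in Alice's role, adding an empty first message if necessary. The original decoders, applied to the simulated transcript, have unchanged distortions.

**Lower bound.** Take $X,Y,L$ from Theorem 3. Let $I_0=I(XY;L)$, and let $\varepsilon_0=cn/r$ be the overhead guaranteed there. Since the sources will remain independent, "cost" means $I_A+I_B=I_E$. We first replace the public output by an output of Alice alone, and then construct a distortion measure.

Give Bob additional independent *passwords* $P=(P_\ell)$, one for each value $\ell$ of $L$, each uniform on $[M]$. Let $V^*$ be the channel from the enlarged inputs to $(L,P_L)$. Alice can produce an output with this law at cost $I^*=I_0+\log M$: the parties run $L$, and Bob sends $P_L$.

We claim that, for some $M$, every $r$-message protocol in which Alice's output has law $V^*$ costs more than $I^*+\varepsilon_0/2$. Her output may be randomized.

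Suppose instead that for every $M$ there is such a protocol $\Pi$ of cost at most $I^*+\varepsilon_0/2$. Given $\Pi$, Alice's output is independent of $P$. So if she can output $(\ell,a)$ with positive probability, then $\Pi$ determines that $P_\ell=a$. Let $\kappa(\Pi)\ge1$ be the number of values $\ell$ that she can output. Then $I(P;\Pi)\ge\mathbb E\kappa\cdot\log M$, and

$$I_0+\log M+\varepsilon_0/2\ \ge\ I(XYP;\Pi)\ \ge\ \mathbb E\kappa\cdot\log M+I(XY;P,\Pi).$$

Thus $I(XY;P,\Pi)\le I_0+\varepsilon_0/2$, and $\mathbb P(\kappa>1)\to0$ as $M\to\infty$.

Now $(P,\Pi)$ is an $r$-message protocol for $(X,Y)$, since the first speaker can draw $P$ and announce it. When $\kappa=1$, its transcript determines $\ell$. So it has a public output whose law tends to that of $L$ on every input. Lemma 5 yields an exact simulation of cost at most $I_0+\varepsilon_0/2$, contradicting Theorem 3. This proves the claim.

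Fix such an $M$. Let $\mathcal K$ be the set of pairs $(V,R)$, where $V$ is Alice's output channel and $R$ is the cost, over all $r$-message protocols. It is compact by Lemma 5 and convex by time sharing. It is disjoint from the closed ray $\{V^*\}\times(-\infty,I^*+\varepsilon_0/2]$. Strict separation gives a vector $\xi$ and a number $\lambda\ge0$ with

$$\langle\xi,V\rangle+\lambda R>\langle\xi,V^*\rangle+\lambda(I^*+\varepsilon_0/2)\qquad\text{for all }(V,R)\in\mathcal K.$$

Consequently $\langle\xi,V\rangle\le\langle\xi,V^*\rangle$ implies $R>I^*+\varepsilon_0/2$.

The source has full support, so dividing $\xi$ by the source probabilities expresses $\langle\xi,V\rangle$ as an expected distortion $\mathbb Ed_A$. A positive affine rescaling puts the values of $d_A$ in $[0,1]$. Let $D_A$ be its expectation under $V^*$, and take $d_B=0$, $D_B=0$. Then $R_\infty\le I^*$ and $R_r\ge I^*+\varepsilon_0/2$. ∎

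## 6. Proof of Corollary 4

Exact simulation preserves correctness on every input, and $\min(|\mathcal X|,|\mathcal Y|)\le\sqrt N$. This gives the first assertion.

For the second, it suffices to compute the $r$-message optimum within $\alpha/2$ for some $r=O(\sqrt N/\alpha)$. We discretize the recursion of Ma and Ishwar [5].

For a rectangle $\mathcal R\subseteq\mathcal X\times\mathcal Y$ and a law $\nu$ on it, let $J_t(\mathcal R,\nu)$ be the least cost of a $t$-message protocol, with a specified first speaker, that is correct on all of $\mathcal R$. Then $J_0$ is $0$ if $f$ is constant on $\mathcal R$, and $\infty$ otherwise. Further,

$$J_t(\mathcal R,\nu)=\min\Big\{\text{cost of the first message}+\sum_m\mathbb P(m)\,J_{t-1}(\mathcal R_m,\nu_m)\Big\}.$$

Here the speaker alternates, $\mathcal R_m$ is the rectangle on which message $m$ is possible, and $\nu_m$ is the posterior. If $\mathcal R_m\neq\emptyset$ but $\mathbb P(m)=0$, take $\nu_m$ arbitrary and use $0\cdot\infty=\infty$. Apply the argument of Lemma 5 to the normalizations and the total cost only. It shows that $N+2$ values of $m$ suffice.

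Round the first-message probabilities to multiples of $\eta$ without enlarging their supports, which preserves correctness. Round the prior and the posteriors in the same way. For fixed $\mathcal R$, the set of correct protocols does not depend on $\nu$. So by continuity, each level of the recursion introduces error $O(N\eta\log(N/\eta))$.

Taking $1/\eta$ to be a suitable integer of size $(N/\alpha)^{O(1)}$ makes the total error, including numerical evaluation of entropies, at most $\alpha/2$. There are $(1/\eta)^{O(N^2)}$ pairs of a rounded state and a rounded channel. Dynamic programming over the $r$ levels gives the stated running time. ∎
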